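\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black, citecolor=black}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[subsection]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\topic}[1]{\bigskip{\textbf{\sffamily #1}}}

\title{A short proof of Birkar's theorem on singularities of Fano fibrations}
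\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Shokurov's conjecture on the singularities of the base of a Fano type fibration, first proved by Birkar. Boundedness of Fano varieties is applied once, to the generic fibre. The rest of the argument relies on Kawamata-Viehweg vanishing, a Newton polygon, and Dirichlet approximation. It uses neither complements nor toroidalisation.

The proof also covers polarised log Calabi-Yau fibrations. If the total space is $\epsilon$-lc and the generic fibre has dimension $d$ and bounded degree, then the log discrepancies of the base are at least a constant times $\epsilon^{d+1}$. This exponent is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents


\section{\bf Introduction}

Throughout, the ground field $k$ is algebraically closed and has characteristic zero.\\

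Let $f\colon X\to Z$ be a Fano fibration. M$^{\rm c}$Kernan conjectured that a positive lower bound for the log discrepancies of $X$ forces one for $Z$. Shokurov made a stronger conjecture, which also controls the degenerate fibres of $f$. The toric case of M$^{\rm c}$Kernan's conjecture is due to Alexeev and Borisov \cite{AB}, and toric forms of Shokurov's conjecture are treated in \cite{BC,C-toric}. Birkar proved Shokurov's conjecture first when the general fibre is bounded together with the support of its boundary \cite{B-base}, and then in general \cite{B-main}. The purpose of this paper is to give a much shorter proof of the general case.

\topic{Fano type fibrations.}
Suppose that $(X,B)$ is a klt pair and $f\colon X\to Z$ is a contraction with $K_X+B\sim_\Q 0/Z$. The canonical bundle formula
$$
K_X+B\sim_\Q f^*(K_Z+B_Z+M_Z)
$$
makes $(Z,B_Z+M_Z)$ a generalised pair, whose log discrepancies are lc thresholds of fibres (see \ref{ss-adjunction}). Here is the main theorem of \cite{B-main}.

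\begin{thm}[{Birkar \cite[Theorem 1.1]{B-main}}]\label{t-main}
For all $d\in\N$ and $\epsilon\in\R^{>0}$ there exists $\delta=\delta(d,\epsilon)>0$ with the following property. Suppose that $(X,B)$ is a pair with rational coefficients, $f\colon X\to Z$ is a contraction, and
\begin{itemize}
\item $\dim X-\dim Z=d$ and $(X,B)$ is $\epsilon$-lc,
\item $K_X+B\sim_\Q 0/Z$, and
\item $-K_X$ is big over $Z$.
\end{itemize}
Then $(Z,B_Z+M_Z)$ is generalised $\delta$-lc.
\end{thm}

M$^{\rm c}$Kernan's conjecture and the boundedness of multiplicities of fibres over curves are immediate consequences \cite[Corollaries 1.2 and 1.3]{B-main}.

The proof in \cite{B-main} starts from boundedness of Fano varieties \cite{B-BAB} and of relative complements \cite{B-Fano}. It alters the fibration to a relatively bounded toroidal one using towers of nodal curves \cite{B-tor}, and moves the pair to a projective bundle through a correspondence and several minimal model programs. It then solves a toric problem and appeals to the toric case \cite{BC}. Logarithmic geometry gives another source of toroidal models \cite{BQ}, but we are not aware of another proof of the theorem.

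Of these ingredients we keep only boundedness of Fano varieties. It provides a polarisation of bounded degree on the generic fibre, and the minimal model program enters only to pass to the anti-canonical model of that fibre. We use no result of \cite{B-main}, \cite{B-tor}, \cite{B-base} or \cite{BC}, and there is no induction on dimension.

\topic{Polarised log Calabi-Yau fibrations.}
Once the polarisation is given, the Fano condition plays no role. The statement that we actually prove is the following.

\begin{thm}\label{t-polarised}
For all $d,r\in\N$ there exists $\gamma=\gamma(d,r)>0$ with the following property. Suppose that $(X,B)$ is a pair with rational coefficients, $f\colon X\to Z$ is a contraction, and
\begin{itemize}
\item $\dim X-\dim Z=d$ and $(X,B)$ is $\epsilon$-lc for some $\epsilon\in(0,1]$,
\item $K_X+B\sim_\Q 0/Z$, and
\item the generic fibre of $f$ carries an integral divisor $L$ such that $|L|$ defines a generically finite map and $\vol(L)\le r$.
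\end{itemize}
Then $(Z,B_Z+M_Z)$ is generalised $\gamma\epsilon^{d+1}$-lc.
\end{thm}

The proof gives an explicit, though very small, value of $\gamma$. The exponent $d+1$ cannot be lowered (Example \ref{exa-sharp}). Explicit bounds were obtained earlier by Chen for Fano type fibrations of relative dimension one \cite{C-one} and for toric fibrations \cite{C-toric}. We also recover \cite[Theorem 1.9]{B-main}, which we phrase in terms of the generic fibre.

\begin{cor}\label{c-cy}
In Theorem \ref{t-main}, replace the bigness of $-K_X$ by the existence of a big integral divisor of volume at most $v$ on the generic fibre. Then the conclusion holds with $\delta$ depending only on $d,\epsilon,v$.
\end{cor}

\topic{Outline of the proof.}
One reduces to bounding from below the lc threshold $c$ of a fibre $\{t=0\}$ over a curve. Thus $c=a(T,X,B)/\ord_Tt$ for some divisor $T$ over $X$, and the difficulty is that $\ord_Tt$ might be huge. There are two steps.

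Step 1. For a suitable $T$, we find rational functions $x_1,\dots,x_d$ of bounded degree on the generic fibre in which $\ord_T$ is a monomial valuation (Proposition \ref{p-coordinates}). The leading terms along $T$ of the sections of $nL$ span a space whose dimension has order $n^d$. Suppose that they are all algebraic over the leading terms of the sections of $L$, and that these have transcendence degree less than $d$. Then vanishing bounds the same dimension by a uniform constant times $n^{d-1}$. So the transcendence degree must go up at a bounded value of $n$, and we repeat this at most $d$ times.

Step 2. We vary the weights of $x_1,\dots,x_d$. The least normalised log discrepancy of a divisor with given weights can be read off from one Newton polygon. It is therefore a Lipschitz function of the weights, and the Lipschitz constant does not depend on the coefficients of $B$. Dirichlet's theorem supplies nearby weights with bounded denominator. If $c$ were too small, these would give a divisor with log discrepancy less than $\epsilon$ (Proposition \ref{p-threshold}).

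\topic{Sources and related work.}
The plan of comparing $T$ with a toric divisor through a map of bounded degree is Birkar's \cite{B-main,B-tor}. Our contribution is to obtain the map by counting sections, and to use it through a Lipschitz estimate. Step 2 extends the pigeonhole argument used in the toric case \cite{AB}. Diophantine approximation of monomial valuations is also familiar from K-stability \cite{LX-val}, and the normalised log discrepancy is essentially the weight function of Musta\c{t}\u{a} and Nicaise \cite{MN}. In Step 1, tie breaking and base change are used as in \cite{LX-special}, and the use of vanishing follows the proof of the Shokurov-Koll\'ar connectedness theorem \cite[Theorem 5.48]{KM}.

Some recent preprints use related tools for other purposes. Jiao \cite{Jiao} proves a global analogue over $\PP^n$ of the multiplicity theorem \cite[Theorem 1.10]{B-main} without an auxiliary lc boundary. He uses successive projections and studies valuations of roots as monomial weights vary. The work on klt complements in \cite{OAI-compl,OAI-Cartier}, which takes results of \cite{B-main} as input, involves counting sections with independent initial terms, rounding their values, and bounding the variation of discrepancies in charts.

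\topic{Organisation.}
Section 2 fixes notation and recalls standard facts. Sections 3 and 4 carry out the two steps above. Section 5 deduces Theorem \ref{t-polarised}, Theorem \ref{t-main} and Corollary \ref{c-cy}.


\section{\bf Preliminaries}

Varieties are irreducible and quasi-projective, and $\N=\{1,2,\dots\}$. A \emph{contraction} is a projective morphism $f\colon X\to Z$ of normal varieties such that $f_*\OO_X=\OO_Z$; its generic fibre is geometrically integral. For a divisor $D$ we regard $H^0(D)$ as a space of rational functions. We abbreviate simple normal crossing to snc.

\subsection{Log discrepancies}\label{ss-discrepancies}
We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over $X$, allowing $B$ to have negative coefficients. The word \emph{pair} is reserved for $B\ge0$, and a pair is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$. We need three facts \cite[Corollary 2.31 and proof of Proposition 5.20]{KM}. In the first two, $X$ is smooth and $\Supp B$ is snc.
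\begin{enumerate}
\item If all coefficients of $B$ are at most $1-\epsilon$, where $0\le\epsilon\le1$, then $a(E,X,B)\ge\epsilon$ for every $E$.
\item If one component $T$ of $B$ has coefficient $1$ and the others have coefficient less than $1$, then $a(E,X,B)>0$ for every $E\ne T$.
\item Let $\pi\colon X'\to X$ be a generically finite, projective and surjective morphism of normal varieties, and write $K_{X'}+B'=\pi^*(K_X+B)$. For a prime divisor $E'$ over $X'$, the restriction of $\ord_{E'}$ to $k(X)$ is $\rho\ord_E$ for some $\rho\in\N$ and some $E$ over $X$, and $a(E',X',B')=\rho\,a(E,X,B)$.
\end{enumerate}

\subsection{The base of a fibration}\label{ss-adjunction}
Let $(X,B)$ be a klt pair and $X\to Z$ a contraction with $K_X+B\sim_\Q0/Z$. Let $D$ be a prime divisor on a resolution $Z'$ of $Z$. Choose a resolution $W\to X$, with $K_W+B_W$ the pullback of $K_X+B$, such that $g\colon W\to Z'$ is a morphism and $\Supp B_W\cup g^{-1}D$ is snc. Put
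$$
c_D=\min_E\frac{a(E,X,B)}{\ord_E g^*D},
$$
where $E$ runs over the components of $g^*D$ dominating $D$. This is the lc threshold of $g^*D$ over the generic point of $D$. By definition the discriminant $B_{Z'}$ has coefficient $1-c_D$ along $D$. Hence $(Z,B_Z+M_Z)$ is generalised $\delta$-lc exactly when $c_D\ge\delta$ for all $Z'$ and $D$. No property of the moduli part will be used.

\subsection{Vanishing}\label{ss-vanishing}
We use the Kawamata-Viehweg theorem in the following form \cite[Theorem 1-2-3]{KMM}. Let $X$ be smooth and projective over an affine variety $Z$, possibly a point. Let $D$ be an integral divisor with $D\equiv K_X+\Theta+N$ over $Z$, where $\Theta$ is a $\Q$-divisor with snc support and coefficients in $[0,1)$, and $N$ is a $\Q$-divisor which is nef and big over $Z$. Then $H^1(X,D)=0$.

\subsection{Volume}
Let $L$ be an integral divisor on a geometrically integral normal projective variety of dimension $d$, over a field of characteristic zero. Its volume is $\vol(L)=\limsup d!\,h^0(nL)/n^d$, which equals $L^d$ when $L$ is Cartier and nef. If $|L|$ defines a generically finite map, then for all $n\in\N$
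\begin{equation}\label{e-sections}
\frac{n^d}{d!}\le\binom{n+d}{d}\le h^0(nL)\le n^d\vol(L)+d.
\end{equation}
For the lower bound, take the monomials of degree at most $n$ in $d$ algebraically independent ratios of sections of $L$. For the upper bound, note that the image of the map given by $|nL|$ is non-degenerate of dimension $d$. Its degree is therefore at least $h^0(nL)-d$, and it is at most $\vol(nL)$.

\subsection{Monomial valuations}\label{ss-monomial}
Let $X\to Z$ be a contraction of relative dimension $d$ onto a smooth curve. Let $\K=k(Z)$, and let $t$ be a local parameter at a closed point $z\in Z$. For a prime divisor $E$ over $X$ mapping to $z$, put
$$
v_E=\frac{\ord_E}{\ord_Et}.
$$
This valuation of $k(X)$ extends $\ord_z$. Let $x=(x_1,\dots,x_d)$ be a transcendence basis of $k(X)$ over $\K$. Each $\beta\in\Q^d$ defines a valuation $u_\beta$ of $\K(x)$ by
$$
u_\beta\Big(\sum_I\phi_Ix^I\Big)=\min_I\{\ord_z\phi_I+I\cdot\beta\},\qquad \phi_I\in\K.
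$$
We say that $E$ is \emph{monomial in $x$ with weight $\beta$} if $v_E$ restricts to $u_\beta$.

\begin{lem}\label{l-monomial}
Let $q\in\N$ and $\beta\in\frac1q\Z^d$. Every extension of $u_\beta$ to $k(X)$ is of the form $v_E$. Moreover, $\ord_Et\le q\,[k(X):\K(x)]$, and the form
$$
\frac{dt}{t}\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}
$$
has a pole of order exactly one along $E$.
\end{lem}
\begin{proof}
Let $w$ be an extension. On $k(t,x)$ it is proportional to the order along the toric divisor given by the ray through $(1,\beta)$, and the form has a simple pole along this divisor. Normalise a toric variety containing the divisor in the finite extension $k(X)$ of $k(t,x)$. Then $w$ is proportional to $\ord_E$ for a prime divisor $E$ lying above it, and the pole along $E$ is simple by the Hurwitz formula. Since $w$ extends $\ord_z$ and $X\to Z$ is proper, $E$ is a divisor over $X$ mapping to $z$, and $w=v_E$.

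The value group of $w$ is $(\ord_Et)^{-1}\Z$. The value group of $u_\beta$ has index at most $[k(X):\K(x)]$ in it and is contained in $\frac1q\Z$. This gives the bound on $\ord_Et$.
\end{proof}


\section{\bf Coordinates of bounded degree along lc places}

In this section we show that the lc threshold of a fibre is computed by a divisor which is monomial in functions of bounded degree. The $\epsilon$-lc condition is not needed for this.

\subsection{Degenerations}\label{ss-setup}
Let $d,r\in\N$. A \emph{$(d,r)$-degeneration} consists of
\begin{itemize}
\item a contraction $f\colon X\to Z$ from a smooth variety of dimension $d+1$ onto a smooth affine curve, a closed point $z\in Z$, and a function $t$ on $Z$ with $\Div(t)=z$,
\item a $\Q$-divisor $B$ with coefficients less than $1$, possibly negative, such that $\Supp B\cup f^{-1}z$ is snc and $K_X+B\sim_\Q0$, and
\item an integral divisor $L\ge0$ on the generic fibre $F$ such that $|L|$ defines a generically finite map, $\vol(L)\le r$, and $B|_F+L\ge0$.
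\end{itemize}
We write $\K=k(Z)$. The \emph{threshold} of the degeneration is
$$
c=\min_E\frac{a(E,X,B)}{\ord_Et},
$$
where $E$ runs over the prime divisors over $X$ mapping to $z$. We say that $E$ \emph{computes} $c$ if it attains the minimum. By \ref{ss-discrepancies}(1), some component of $f^*z$ does so. Replacing $L$ by $lL$, for $l\in\N$, gives a $(d,l^dr)$-degeneration with the same threshold.

\begin{prop}\label{p-coordinates}
For all $d,r\in\N$ there exists $l=l(d,r)\in\N$ such that every $(d,r)$-degeneration admits
\begin{itemize}
\item a prime divisor $T$ over $X$ computing $c$, and
\item a transcendence basis $x_1,\dots,x_d\in H^0(F,lL)$ of $k(X)$ over $\K$ in which $T$ is monomial.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1.} We choose $T$ by tie breaking. The closure of $L$ is big over $Z$, so Kodaira's lemma gives an ample $\Q$-divisor $A$ on $X$ with $A|_F\le L$. Take a log resolution of $\Supp A\cup\Supp B\cup f^{-1}z$. On it, replace $B$ by its crepant pullback, and $A$ by its pullback minus a small effective exceptional divisor so that it stays ample. Replace $L$ by its pullback plus an effective exceptional divisor so that $B|_F+L\ge0$ still holds. Neither $c$ nor the spaces $H^0(F,nL)$ change. So we may assume that $\Supp A\cup\Supp B\cup f^{-1}z$ is snc.

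Write $f^*z=\sum m_jT_j$, and let $a_j,b_j$ be the coefficients of $T_j$ in $A,B$. Ampleness is an open condition, so we may assume that the numbers $a_j/m_j$ are distinct. For small rational $\tau>0$, the numbers
$$
c_j=\frac{1-b_j+\tau a_j}{m_j}
$$
are then distinct, and the least one, say $c_1$, belongs to a component $T=T_1$ computing $c$. Put $\Delta=B-\tau A+c_1f^*z$. As $\tau$ is small,
\begin{itemize}
\item[(i)] $\Delta$ has snc support, coefficient $1$ along $T$, and all other coefficients less than $1$,
\item[(ii)] $-(K_X+\Delta)\sim_\Q\tau A$ is ample, and
\item[(iii)] $-\Delta|_F\le2L$.
\end{itemize}
From now on $T$ and $\Delta$ are fixed, and we use only (i)--(iii). These properties persist if $L$ is replaced by a positive multiple.

\medskip
\emph{Step 2.} We make a base change and define the spaces of leading terms. Put $m=\ord_Tt$, $s=t^{1/m}$ and $\K'=\K(s)$. Let $Z'$ be the normalisation of $Z$ in $\K'$; then $\Div(s)$ is a single reduced point $z'$. The field $k(X)\otimes_\K\K'$ is a cyclic extension of $k(X)$ with group $G=\operatorname{Gal}(\K'/\K)$. Let $X'$ be a resolution of the normalisation of $X$ in this field, let $\pi\colon X'\to X$ be the induced morphism, and write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$. We always choose $X'$ so that $\Supp\Delta'$ is snc.

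Let $S_1,\dots,S_\nu$ be the prime divisors on $X'$ mapping onto $T$, and let $S=\sum S_i$. The group $G$ permutes the valuations $\ord_{S_i}$ transitively. At the generic point of $T$ we are extracting an $m$-th root of a unit, so $\pi$ is \'etale there. Hence $\ord_{S_i}$ extends $\ord_T$, and $\ord_{S_i}s=1$. By (i) and \ref{ss-discrepancies}(2),(3), the $S_i$ have log discrepancy zero for $(X',\Delta')$, and every other divisor over $X'$ has positive log discrepancy. In particular, the $S_i$ are disjoint, since blowing up an intersection would produce a further divisor with log discrepancy zero.

For $n\in\N$ define the $G$-stable $\OO_{Z',z'}$-module
$$
\Lambda_n=\{\xi\in H^0(F,nL)\otimes_\K\K' \mid \ord_{S_i}\xi\ge0\ \text{for all } i\}.
$$
It is free of rank $h^0(F,nL)$. Indeed, the scheme $X'\times_{Z'}\Spec k[[s]]$ is regular and integral, and has the same fibre over $z'$ as $X'$. So $\min_i\ord_{S_i}$ defines a norm on $H^0(F,nL)\otimes_\K k((s))$. Any two norms on a finite-dimensional space over a complete field are equivalent. Thus, in a fixed basis, the coordinates of the elements of $\Lambda_n$ have poles of bounded order at $z'$. So $\Lambda_n$ is finitely generated, and it clearly spans $H^0(F,nL)\otimes_\K\K'$.

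Let $V_n\subset k(S_1)$ be the $k$-vector space of restrictions of elements of $\Lambda_n$. As $\ord_{S_i}s=1$ for all $i$, restriction embeds $\Lambda_n/s\Lambda_n$ into $\bigoplus_ik(S_i)$. By the action of $G$, its images in the $\nu$ summands have the same dimension. Therefore
\begin{equation}\label{e-lower}
h^0(F,nL)\le\nu\dim V_n.
\end{equation}
Let $e(n)\le d$ be the transcendence degree of $k(V_n)$ over $k$. Since $L\ge0$, we have $1\in\Lambda_1\subseteq\Lambda_2\subseteq\cdots$, so $e(n)$ is non-decreasing.

It suffices to find $l=l(d,r)$ with $e(l)=d$. To see this, note that $\Lambda_l$ is spanned over $k$ by eigenvectors of $G$, and that each eigenvector is a power of $s$ times an element of $H^0(F,lL)$. So we can choose $\xi_i=s^{j_i}x_i\in\Lambda_l$, for $1\le i\le d$, with $x_i\in H^0(F,lL)$ and with algebraically independent restrictions to $S_1$. This independence means that
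$$
\ord_{S_1}\Big(\sum_I\phi_I\xi^I\Big)=\min_I\ord_{S_1}(\phi_I\xi^I)\qquad\text{for all }\phi_I\in\K'.
$$
Absorbing powers of $s$ into the $\phi_I$ gives the same formula with $x$ in place of $\xi$. Hence $x$ is a transcendence basis in which $T$ is monomial.

\medskip
\emph{Step 3.} Until the end of Step 5, fix $n\in\N$ and assume that
$$
e:=e(1)=e(n)<d.
$$
We will bound $n$. In this step we bound $\nu$, and the number of sections of an adjoint divisor on $S_1$, by
$$
R:=(d+2)^dr+d.
$$

Choose finite sets of generators of $\Lambda_1$ and of $\Lambda_n$, each containing $1$. After blowing up $X'$, they generate invertible subsheaves $\OO_{X'}(H)$ and $\OO_{X'}(M)$ of the sheaf of rational functions, and $\Supp\Delta'\cup\Supp M$ is snc. The divisors $H,M$ are effective and base point free, and contain no $S_i$. The generic fibre of $X'\to Z'$ maps birationally to $F_{\K'}$, and the pushdowns of $H,M$ to $F_{\K'}$ are at most $L,nL$ respectively. Put
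$$
D=\lceil\tfrac1nM-\Delta'\rceil+S+(d-1)H.
$$
The coefficients of $\Delta'$ are $1$ along $S$ and less than $1$ elsewhere, so $D$ is effective and contains no $S_i$. Moreover,
\begin{equation}\label{e-adjoint}
D=K_{X'}+S+\Theta+A'+\tfrac1nM+(d-1)H,
\end{equation}
where $A'=-\pi^*(K_X+\Delta)$ and $\Theta=\lceil\frac1nM-\Delta'\rceil-(\frac1nM-\Delta')$. Here $\Theta$ has coefficients in $[0,1)$ and contains no $S_i$, and $S+\Theta$ has snc support. By (ii), $A'$ is nef and big over $Z'$. So $H^1(X',D-S)=0$ by \ref{ss-vanishing}, and we get a surjection
$$
H^0(X',D)/sH^0(X',D)\longrightarrow\bigoplus_{i=1}^\nu H^0(S_i,D|_{S_i}).
$$
The dimension of the left side is the rank of the finitely generated torsion-free $k[Z']$-module $H^0(X',D)$. By (iii), the pushdown of $D$ to $F_{\K'}$ is at most $(d+2)L$, so this rank is at most $R$ by \eqref{e-sections}. Each summand on the right is non-zero because $D|_{S_i}\ge0$. Thus
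\begin{equation}\label{e-R}
\nu\le R\qquad\text{and}\qquad h^0(S_1,D|_{S_1})\le R.
\end{equation}

\medskip
\emph{Step 4.} In this step assume $e\ge1$. The spaces $V_1$ and $V_n$ are base point free spaces of sections of $H|_{S_1}$ and $M|_{S_1}$, so they define a morphism from $S_1$ to a product of two projective spaces. Let $g\colon S_1\to Y$ be the contraction in its Stein factorisation. Then $H|_{S_1}\sim g^*H_Y$ and $M|_{S_1}\sim g^*M_Y$ for base point free divisors $H_Y,M_Y$. Since $V_1\subseteq V_n$ and $e(1)=e(n)=e$, we have $\dim Y=e$ and both $H_Y$ and $M_Y$ are big. We claim that
\begin{equation}\label{e-degree}
\sigma:=M_Y\cdot H_Y^{e-1}<(R+1)n.
\end{equation}

Put $q=\lfloor\sigma/n\rfloor$; we must show $q\le R$. Take $e-1$ general members of $|H_Y|$. By Bertini's theorem their intersection is a smooth irreducible curve $C$ (if $e=1$, then $C=Y$). For $0\le j\le e-1$, let $U_j\subseteq S_1$ be the inverse image of the intersection of the first $j$ members. Let $U_e$ be the union of $q$ general fibres of $U_{e-1}\to C$. In the chain
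$$
S_1=U_0\supset U_1\supset\dots\supset U_e,
$$
each term is a smooth divisor in the previous one and is transversal to the strata of $\Theta|_{S_1}$. For $0\le j\le e-1$, adjunction and \eqref{e-adjoint} give
$$
D|_{U_j}-U_{j+1}\equiv K_{U_j}+\Theta|_{U_j}+A'|_{U_j}+N_j,
$$
where
$$
N_j=\big(\tfrac1nM+(d-1-j)H\big)|_{U_j}-U_{j+1}.
$$
The divisor $N_j$ is nef. For $j<e-1$ this holds because $U_{j+1}\sim H|_{U_j}$. For $j=e-1$ it holds because $\frac1nM|_{U_{e-1}}-U_e$ is numerically the pullback of a divisor of degree $\sigma/n-q\ge0$ on $C$. Also $A'|_{U_j}$ is nef and big, since $\pi$ is generically finite on $S_1$ and hence on the general complete intersection $U_j$.

By \ref{ss-vanishing}, all the maps $H^0(D|_{U_j})\to H^0(D|_{U_{j+1}})$ are surjective. Now $U_e$ consists of $q$ disjoint fibres, none of which lies in the effective divisor $D$. Hence
$$
q\le h^0(D|_{U_e})\le h^0(D|_{S_1})\le R,
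$$
which proves \eqref{e-degree}.

\medskip
\emph{Step 5.} We compare the two rates of growth. If $e\ge1$, the Hodge type inequality for nef divisors \cite[Theorem 1.6.1]{Laz} gives $\sigma^e\ge M_Y^e\,(H_Y^e)^{e-1}\ge M_Y^e$. Using \eqref{e-sections} on $Y$, then \eqref{e-degree} and $e\le d-1$, we obtain
$$
\dim V_n\le h^0(Y,M_Y)\le\sigma^e+e\le d\,(R+1)^{d-1}n^{d-1}.
$$
The resulting bound on $\dim V_n$ also holds if $e=0$, since then $V_n=k$. Together with \eqref{e-sections}, \eqref{e-lower} and \eqref{e-R}, it gives
$$
\frac{n^d}{d!}\le h^0(F,nL)\le R\dim V_n<d\,(R+1)^dn^{d-1}.
$$
Therefore $n<n_0(d,r):=d\cdot d!\,(R+1)^d$.

\medskip
\emph{Step 6.} We have shown that if $e(1)<d$, then $e(n_0(d,r))>e(1)$. Define $l_0=1$ and $l_{i+1}=l_i\,n_0(d,l_i^dr)$. Apply Steps 3--5 to $l_iL$ in place of $L$, with the same $T$ and $\Delta$. This replaces $V_n$ by $V_{l_in}$, and shows that either $e(l_i)=d$ or $e(l_{i+1})>e(l_i)$. Hence $e(l_d)=d$, and by Step 2 we can take $l=l_d$.
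\end{proof}


\section{\bf Thresholds of fibres over curves}

In this section we bound the threshold of a degeneration by varying the weights of the coordinates found above.

\begin{prop}\label{p-threshold}
For all $d,r\in\N$ there exists $\gamma=\gamma(d,r)>0$ with the following property. If $\epsilon\in(0,1]$ and the coefficients of $B$ in a $(d,r)$-degeneration are at most $1-\epsilon$, then $c\ge\gamma\epsilon^{d+1}$.
\end{prop}
\begin{proof}
\emph{Step 1.} We express log discrepancies through one rational function. Take $l$, $T$ and $x$ as in Proposition \ref{p-coordinates}, and let $\alpha\in\Q^d$ be the weight of $T$. Replacing $L$ by $lL$ and $r$ by $l^dr$, we may assume that $x_i\in H^0(F,L)$. Put
$$
\omega=\frac{dt}{t}\wedge dx_1\wedge\dots\wedge dx_d.
$$
As $K_X+B\sim_\Q0$, there are $p\in\N$ and $y\in k(X)^\times$ such that
$$
\Div(y)=p\,(\Div(\omega)+B).
$$
We have no bound on $p$, but it will cancel. For each prime divisor $E$ over $X$,
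$$
a(E,X,B)=1+\ord_E\omega-\tfrac1p\ord_Ey.
$$
If $E$ is monomial in $x$ with weight $\beta$, then $1+\ord_E\omega=\sum\ord_Ex_i$ by Lemma \ref{l-monomial}. In that case
\begin{equation}\label{e-weight}
\frac{a(E,X,B)}{\ord_Et}=\sum_i\beta_i-\frac1p\,v_E(y).
\end{equation}

\medskip
\emph{Step 2.} We bound the degree of the equation of $y$. Along the divisors of $F$, the form $\omega$ has no poles outside $\Supp L$, and the logarithmic form $\omega/(x_1\cdots x_d)$ has at most simple poles. So $\Div(\omega)|_F\ge-(d+1)L$. Since $B|_F\ge-L$, we get $y\in H^0(F,nL)$ with $n=p(d+2)$.

Let $\sum_jP_j(x)y^j=0$ be the irreducible polynomial relation among $x_1,\dots,x_d,y$ over $\K$. By Gauss's lemma it is a minimal equation of $y$ over $\K(x)$, and $P_0\neq 0$ because $y\ne0$. Let $\tilde F\to F$ be a resolution on which $(1:x_1:\dots:x_d)$ and $(1:y)$ define morphisms to $\PP^d_\K$ and $\PP^1_\K$. Let $H$ and $M$ be the pullbacks of the hyperplanes at infinity. Both $H$ and $\frac1nM$ are nef and are at most the pullback of $L$. Therefore
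\begin{equation}\label{e-field-degree}
[k(X):\K(x)]=H^d\le r.
\end{equation}
The image of $\tilde F$ in $\PP^d_\K\times\PP^1_\K$ is the hypersurface defined by the relation, and its degree in the first factor is $\max_j\deg P_j$. By the projection formula,
\begin{equation}\label{e-poly-degree}
\deg P_j\le H^{d-1}\cdot M\le n\big(H+\tfrac1nM\big)^d\le n\vol(2L)\le p\,(d+2)2^dr.
\end{equation}

\medskip
\emph{Step 3.} We prove a Lipschitz estimate. For $\beta\in\Q^d$ put
$$
\Phi(\beta)=\min\Big\{\frac{a(E,X,B)}{\ord_Et}\ \Big|\ E\text{ is monomial in $x$ with weight }\beta\Big\}.
$$
By Lemma \ref{l-monomial}, the valuations $v_E$ occurring here are exactly the finitely many extensions of $u_\beta$ to $k(X)$. Since $T$ computes $c$, we have $\Phi(\alpha)=c$.

Extend $u_\beta$ to an algebraic closure of $\K(x)$. The extensions of $u_\beta$ to $k(X)$ are those induced by the $\K(x)$-embeddings of $k(X)$ into this closure. So the numbers $v_E(y)$ are exactly the values of the conjugates of $y$. The Newton polygon gives the largest of these values, and \eqref{e-weight} becomes
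$$
\Phi(\beta)=\sum_i\beta_i-\frac1p\,\max_{j\ge1,\ P_j\ne0}\frac{u_\beta(P_0)-u_\beta(P_j)}{j}.
$$
Let $\|\cdot\|$ be the maximum norm on $\R^d$. By its definition, $\beta\mapsto u_\beta(P_j)$ is Lipschitz with constant $\deg P_j$. The factor $p$ in \eqref{e-poly-degree} now cancels, and we get
\begin{equation}\label{e-lipschitz}
\Phi(\beta)\le c+\lambda\|\beta-\alpha\|,\qquad\text{where }\lambda=d+(d+2)2^{d+1}r.
\end{equation}

\medskip
\emph{Step 4.} Let $Q=\lceil2r\lambda/\epsilon\rceil$. By Dirichlet's theorem on simultaneous approximation, there are an integer $1\le q\le Q^d$ and $\beta\in\frac1q\Z^d$ with $\|\beta-\alpha\|\le1/(qQ)$. Let $E$ attain the minimum defining $\Phi(\beta)$. By Lemma \ref{l-monomial} and \eqref{e-field-degree}, $\ord_Et\le qr$. By \ref{ss-discrepancies}(1) and \eqref{e-lipschitz},
$$
\epsilon\le a(E,X,B)=(\ord_Et)\,\Phi(\beta)\le qr\Big(c+\frac{\lambda}{qQ}\Big)\le rQ^dc+\frac\epsilon2.
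$$
Since $Q\le3r\lambda/\epsilon$, we conclude that
$$
c\ge\frac{\epsilon^{d+1}}{2r(3r\lambda)^d},
$$
as required.
\end{proof}

\begin{exa}\label{exa-sharp}
A toric example shows that the exponent $d+1$ is optimal. It is not used in the proofs. Let $m$ be a large prime and put $\epsilon=\frac13m^{-1/(d+1)}$. For each integer $1\le q\le\epsilon m$, multiplication by $q$ permutes $(\frac1m\Z/\Z)^d$. So at most $(3\epsilon m)^d$ classes $\alpha$ have $q\alpha$ within distance $\epsilon$ of $\Z^d$. As $\epsilon m(3\epsilon m)^d<m^d$, there is $\alpha\in\frac1m\Z^d$ for which this happens for no such $q$.

Join the primitive vector $(m,m\alpha)$ to the fan of $\PP^d$ in $0\times\R^d$. This gives a toric Fano fibration $X\to\A^1$ with generic fibre $\PP^d$, whose fibre over $0$ has multiplicity $m$. The toric divisor of a primitive vector $(q,w)\in\Z^{\ge0}\times\Z^d$ has log discrepancy at least $q/m+\|w-q\alpha\|\ge\epsilon$. So $(X,B)$ is $\epsilon$-lc for a general $0\le B\sim_\Q-K_X$ with small coefficients. Theorem \ref{t-polarised} applies with $r=1$, and the threshold of the fibre over $0$ is at most $1/m=(3\epsilon)^{d+1}$.
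\end{exa}


\section{\bf Singularities on log Calabi-Yau and Fano fibrations}

In this section we prove the results stated in the introduction. The passage to a one-dimensional base needs no minimal model program, because \ref{ss-setup} allows negative coefficients. Note that the constant $\gamma$ constructed above does not depend on the ground field.

\subsection{Reduction to curves}

\begin{proof}[Proof of Theorem \ref{t-polarised}]
There is nothing to prove if $Z$ is a point. Otherwise, take $D\subset Z'$ and $g\colon W\to Z'$ as in \ref{ss-adjunction}. The coefficients of $B_W$ are at most $1-\epsilon$. We show that $c_D\ge\gamma\epsilon^{d+1}$, with $\gamma$ as in Proposition \ref{p-threshold}.

We may assume $L\ge0$. On the generic fibre of $g$, let $L_W$ be the birational transform of $L$ plus a large multiple of the sum of the prime divisors exceptional over $X$. Then $H^0(L_W)=H^0(L)$, and $H^0(nL_W)\subseteq H^0(nL)$ for all $n$. So $|L_W|$ defines a generically finite map and $\vol(L_W)\le r$. Since $B\ge0$, only exceptional divisors have negative coefficient in $B_W$. Hence we also have $B_W+L_W\ge0$ on the generic fibre.

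Let $b=\dim Z$. Shrinking $Z'$ around the generic point of $D$, we may assume that $Z'$ is affine, $K_W+B_W\sim_\Q0$, and every component of $g^*D$ maps onto $D$. We may also assume that there is an \'etale morphism
$$
(t,t_2,\dots,t_b)\colon Z'\to\A^b\qquad\text{with}\qquad\Div(t)=D.
$$
Let $k'$ be an algebraic closure of $k(t_2,\dots,t_b)$, and base change $W\to Z'$ along $\Spec k'\to\A^{b-1}$. Then $Z'$ becomes a smooth, possibly disconnected, curve over $k'$ on which $t$ has a simple zero $z$. Restrict to a connected affine neighbourhood of $z$ containing no other zero of $t$.

This base change is a localisation followed by a separable algebraic extension of scalars. It preserves smoothness, the snc condition and the coefficients of divisors, and it changes the generic fibre of $g$ only by an extension of its ground field. So we obtain a $(d,r)$-degeneration over $k'$. Every component of $g^*D$ gives rise to at least one component of the fibre over $z$, so the threshold is $c_D$. Now apply Proposition \ref{p-threshold}.
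\end{proof}

\subsection{Polarising the generic fibre}
We use two published results. The first is \cite[Corollary 1.4.3 and Theorem 1.2]{BCHM}: a projective klt pair has a small $\Q$-factorialisation, and if its log canonical divisor is big, then it has a minimal model and a log canonical model.

The second is the boundedness of $\epsilon$-lc Fano varieties of dimension $d$ \cite[Theorem 1.1]{B-BAB}. We use it in its usual numerical form (see also \cite[Lemma 2.24]{B-Fano}): there are $m,r\in\N$, depending only on $d,\epsilon$, such that for every such variety $V$ the divisor $-mK_V$ is very ample and has volume at most $r$. By the Lefschetz principle, the same numbers work over all algebraically closed fields of characteristic zero.

\begin{proof}[Proof of Theorem \ref{t-main}]
We may assume $\epsilon\le1$. Let $F$ be a small $\Q$-factorialisation of the geometric generic fibre of $f$, and let $B_F$ be the induced boundary. Then $(F,B_F)$ is $\epsilon$-lc and $B_F\sim_\Q-K_F$ is big. For small rational $\tau>0$, the pair $(F,(1+\tau)B_F)$ is klt and
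$$
K_F+(1+\tau)B_F\sim_\Q-\tau K_F.
$$
Let $V$ be its log canonical model. Then $-K_V$ is ample, and $H^0(F,-nK_F)=H^0(V,-nK_V)$ for all $n\in\N$. Since $K_F+B_F\sim_\Q0$, the pushdown $(V,B_V)$ has the same log discrepancies as $(F,B_F)$. So $V$ is an $\epsilon$-lc Fano variety of dimension $d$.

With $m,r$ as above, $|-mK_F|$ therefore defines a birational map and $\vol(-mK_F)\le r$. Both properties are unaffected by small modifications and by extension of the ground field. So they hold for the restriction $L$ of $-mK_X$ to the generic fibre of $f$. By Theorem \ref{t-polarised}, we can take $\delta=\gamma(d,r)\,\epsilon^{d+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cy}]
In place of boundedness of Fano varieties we use \cite[Theorem 1.1]{B-pol}. It gives $m=m(d,\epsilon)$ such that $|mN_V|$ is birational whenever $V$ is a projective $\epsilon$-lc variety of dimension $d$ and $N_V$ is a nef and big integral divisor with $N_V-K_V$ pseudo-effective.

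Define $(F,B_F)$ as in the previous proof, and let $N$ be the transform on $F$ of the given big divisor. Choose $0\le N'\sim_\Q N$, and let $V$ be a minimal model of $(F,B_F+\tau N')$ for small rational $\tau>0$. As before, $V$ is $\epsilon$-lc and $H^0(F,nN)=H^0(V,nN_V)$ for all $n\in\N$. The divisor $N_V$ is nef and big, and $N_V-K_V\sim_\Q N_V+B_V$ is big. So $|mN|$ is birational, and Theorem \ref{t-polarised} applies with $r=\lceil m^dv\rceil$.
\end{proof}


\end{document}
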